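\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\K}{\mathcal{K}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\eps}{\varepsilon}

\title{Genus embeddings of all large graphs\\ with minimum degree at least $3n/4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The genus of the complete graphs and the minimum triangulations of surfaces were found by embedding particular nearly complete graphs, one residue modulo 12 at a time. We show that every sufficiently large graph with $n$ vertices, $m$ edges and minimum degree at least $3n/4$ has orientable genus $\lceil (m-3n+6)/6\rceil$ and nonorientable genus $\lceil (m-3n+6)/3\rceil$. The degree bound is best possible for every large $n$. This answers a question of Mohar and Thomassen. For large $n$, it also solves all twelve cases of both classical problems at once, with the missing edges of a minimum triangulation prescribed almost arbitrarily.
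\end{abstract}

\section{Introduction}

All graphs in this paper are simple unless stated otherwise. If $G$ has $n\ge 3$ vertices and $m$ edges, then its orientable and nonorientable genus satisfy the \emph{Euler lower bounds}
$$\gamma(G)\ge\left\lceil\frac{m-3n+6}{6}\right\rceil,\qquad \overline\gamma(G)\ge\left\lceil\frac{m-3n+6}{3}\right\rceil .$$
The Map Color Theorem~\cite{RY68,Rin74} says that complete graphs attain the first bound. To find minimum triangulations, Jungerman and Ringel~\cite{JR80} showed that it is also attained after deleting suitable sets of at most $n-6$ edges, with one small exception. Sun~\cite{Sun20} treated both problems together for $n\equiv 6,8,9,11 \pmod{12}$, using triangular embeddings of $K_{12s+3+k}-K_k$ for $k=3,5,6,8$. He expected that current graphs would give such embeddings for every fixed $k>1$ and large $s$, and that the two problems could be unified in all residues for large $n$.

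A much more general question was asked by Mohar and Thomassen~\cite{MT01}; see also \cite[Problem 1.1]{Sun24b}. Is there a constant $c<1$ such that every graph with minimum degree at least $cn$ and $m\equiv 3n\pmod 6$ triangulates an orientable surface? To our knowledge, this was open even for minimum degree $n-2$. We answer the question and find the exact degree threshold.

\begin{theorem}\label{thm-main}
There is an $n_0$ such that the following hold for all $n\ge n_0$.
\begin{enumerate}
\item[(a)] Every graph on $n$ vertices with minimum degree at least $3n/4$ attains both Euler lower bounds, each by an embedding with at most one nontriangular face.
\item[(b)] There are graphs on $n$ vertices with minimum degree $\lceil 3n/4\rceil-1$, and with any prescribed number of edges modulo $6$, that attain neither bound.
\end{enumerate}
\end{theorem}

Part (a) answers the question with $c=\max\{3/4,\,1-1/n_0\}$, and with $c=3/4$ for large graphs. It also has the following immediate consequence.

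\begin{corollary}
Let $n\ge n_0$, and let $F\subseteq K_n$ have maximum degree at most $n/4-1$. Then $K_n-F$ has an orientable triangular embedding if and only if $(n-3)(n-4)\equiv 2|E(F)|\pmod{12}$. In particular, for large $s$, the graph $K_{12s+3+k}-K_k$ has one for every $1\le k\le 4s+1$.
\end{corollary}

Our proof uses random methods and absorption in place of current graphs, and it does not give an explicit $n_0$. It relies on the recent fractional stability theorem of Delcourt and Postle~\cite{DP26}.

\section{Embeddings in surfaces and the Euler lower bounds}

For background, see \cite{MT01}. An \emph{arc} is an edge with a direction. A \emph{face system} on a graph is a set of closed walks, called \emph{faces}, that together traverse every arc exactly once. A \emph{corner} at $v$ is a passage $u\to v\to u'$ of a face. The corners at $v$ define a permutation of the neighbors of $v$, whose cycles we call the \emph{links} of $v$. If the graph is connected and every vertex has just one link, then the links form a rotation system, and the face system is a cellular embedding in an orientable surface.

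For a cellular embedding in any surface of Euler genus $g$, Euler's formula reads
\begin{equation}\label{eq-euler}
3g=m-3n+6+\sum_{f}(|f|-3),
\end{equation}
where $|f|$ is the length of the face $f$. We prove the following form of Theorem~\ref{thm-main}(a).

\begin{theorem}\label{thm-form}
Let $G$ have $n\ge n_0$ vertices, $m$ edges and minimum degree at least $3n/4$. Let $r\in\{0,\dots,5\}$ and $\kappa\in\{0,1,2\}$ satisfy $m-3n+6+r\equiv3\kappa\pmod 6$. Then $G$ has a cellular embedding in which one face has length $3+r$ and all others are triangles, in a surface that is orientable if and only if $\kappa=0$.
\end{theorem}

By (\ref{eq-euler}), taking $\kappa=0$ gives the orientable bound. Taking $r\le2$ and the appropriate $\kappa\in\{1,2\}$ gives the nonorientable bound.

Given a cut $(A,B)$ of $V(G)$, call an edge or triangle \emph{inner} if it lies within one side. Give weight $2$ to inner edges and $-1$ to crossing edges, and let $w$ denote the total weight of an edge set or walk. An inner triangle has weight $6$, and every other triangle has weight $0$. The \emph{defect} of a vertex $v$ is $\deg v-3n/4$ plus the number of its non-neighbors on the other side. If $|A|=n/2-x$ and $\bar e$ pairs across the cut are non-edges, then
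\begin{equation}\label{eq-defect}
w(G)=2m-3e(A,B)=\sum_v\Big(\deg v-\frac{3n}4\Big)+3x^2+3\bar e\ \ge\ 3x^2+\sum_v\operatorname{defect}(v).
\end{equation}
Let $w^*(G)$ be the minimum of $w(G)$ over all cuts. It is attained by a maximum cut.

\begin{proof}[Proof of Theorem~\ref{thm-main}(b)]
We use Graham's obstruction to triangle decompositions (see \cite{DP26}). Start with $K_{\lfloor n/2\rfloor,\lceil n/2\rceil}$. Add inner edges so that all degrees equal $\lceil 3n/4\rceil-1$, apart from a total excess of $O(1)$ that is used to fix parities and the residue of $m$. Then $w(G)\le -n/4+O(1)$. Every face $f$ has weight at least $-4(|f|-3)$, and the face weights sum to $2w(G)$. So $\sum_f(|f|-3)\ge n/8-O(1)$ in every cellular embedding. Now apply (\ref{eq-euler}).
\end{proof}

We need four results from the literature. A \emph{fractional triangle decomposition} is an assignment of nonnegative weights to triangles that sum to $1$ on each edge.

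\begin{theorem}[{Delcourt and Postle~\cite[Theorem 1.6]{DP26}}]\label{thm-dp}
For each sufficiently small $\sigma>0$ there is $\eps>0$ with the following property. If an $n$-vertex graph $G$ with minimum degree at least $(3/4-\eps)n$ has no fractional triangle decomposition, then at least $(1-\sigma)n$ of its vertices have degree at most $(3/4+\sigma)n$, and it has a cut with at least $(1-\sigma)n^2/4$ edges.
\end{theorem}

Note that these conclusions imply $w^*(G)<3\sigma n^2$.

\begin{theorem}[Goldreich, Goldwasser and Ron~\cite{GGR98}]\label{thm-ggr}
Let $U$ be a uniformly random set of $k$ vertices of an $n$-vertex graph $G$. As $k\to\infty$, the difference $\operatorname{maxcut}(G[U])/k^2-\operatorname{maxcut}(G)/n^2$ tends to $0$ in probability, uniformly in $G$.
\end{theorem}

\begin{theorem}[{Ehard, Glock and Joos~\cite[special case of Theorem 1.2]{EGJ20}}]\label{thm-egj}
Let $\Delta\to\infty$. Consider a $3$-uniform hypergraph with $\Delta^{O(1)}$ edges, maximum degree at most $\Delta$ and maximum codegree at most $\Delta^{1/2}$. Given $\Delta^{O(1)}$ sets of edges, each of size at least $\Delta^{3/2}$, there is a matching containing $(1+o(1))|Q|/\Delta$ members of each given set $Q$.
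\end{theorem}

\begin{theorem}[{Montgomery~\cite[Lemma 2.8]{Mon14}}]\label{thm-mont}
For all large $h$ there is a bipartite graph of maximum degree at most $100$, with sides $U$ and $Y\cup Y'$, where $|U|=3h$ and $|Y|=|Y'|=2h$, such that for every $h$-subset $Y''\subseteq Y'$ there is a perfect matching between $U$ and $Y\cup Y''$.
\end{theorem}

From now on, suppose that Theorem~\ref{thm-form} fails for a sequence of graphs $G$ with $n\to\infty$. Asymptotic notation refers to this sequence, and we pass to subsequences freely.

\section{Operations for additional adjacencies}

We modify face systems in three ways. The first two are the usual edge flip and handle of \cite{Rin74,JR80,Sun20}. Neither changes the number of links at any vertex.

\begin{construction}\label{con-flip}
If $bd$ is absent, replacing the faces $[a,b,c]$ and $[a,c,d]$ by $[b,c,d]$ and $[b,d,a]$ exchanges the edge $ac$ for $bd$.
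\end{construction}

\begin{construction}\label{con-handle}
If the edges of the hexagon $axbzcy$ are absent, they can be added by replacing the faces $[a,b,c]$ and $[x,y,z]$ by
$$[a,b,x],\quad[b,c,z],\quad[c,a,y],\quad[x,y,a],\quad[y,z,c],\quad[z,x,b].$$
The eight triangles are the faces of an octahedron.
\end{construction}

\begin{construction}\label{con-merge}
Suppose that $[v,p,q]$ and $[v,p',q']$ belong to different links of $v$. Replacing them by the \emph{figure-eight} $[v,p,q,v,p',q']$ merges these two links and changes no others. If $pp'$, $pq'$ and $qp'$ are absent, the figure-eight can in turn be replaced by
$$[q,v,p'],\quad[q',v,p],\quad[p,q,p'],\quad[p,p',q'].$$
\end{construction}

We often attach a configuration of bounded size to some given vertices, its \emph{roots}. Its other vertices are \emph{new}, and they must be distinct from each other and from the roots. Its \emph{new edges} are those with a new end, and they must also be distinct. There are \emph{many} such configurations if, for some shape with $j$ new vertices, there are at least $cn^j$ of them, where $c>0$ and the bound on the size depend neither on $n$ nor on the roots. For instance, ``many edges'' means $\Omega(n^2)$ edges. To prove a statement of this kind, it suffices to fix arbitrary roots for each $n$ and pass to a subsequence.

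Forbidding a graph of maximum degree $\sigma n$ as new edges, or forbidding $\sigma n$ vertices as new vertices, destroys only $O(\sigma n^j)$ configurations.

\begin{lemma}\label{lem-greedy}
Suppose that each of at most $\mu n^2$ tasks can be carried out by many configurations, with a common constant $c$, and that each vertex is a root of at most $\mu n$ tasks. Let $F$ have maximum degree at most $\sigma n$. If $\mu$ and $\sigma$ are small in terms of $c$ and the size bound, then we can choose one configuration for each task so that all new edges are distinct and outside $F$, and each vertex lies in $O(\sqrt\mu\,n)$ configurations.
\end{lemma}
\begin{proof}
Choose one at a time, never using as a new vertex one that has already been new $\sqrt\mu\,n$ times. There are $O(\sqrt\mu\,n)$ such vertices, and the edges already chosen have maximum degree $O(\sqrt\mu\,n)$. So only $O((\sigma+\sqrt\mu)n^j)$ configurations are excluded at each step.
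\end{proof}

\section{Hosts and partial embeddings}

In graphs near the threshold, only certain triangles can be used freely. To record this, consider a subgraph $H\subseteq G$ with the following data:
\begin{itemize}
\item a family $\K$ of copies of $K_4$ in $H$, whose triangles are called \emph{allowed};
\item boundedly many subsets of $V(H)$, called \emph{zones};
\item a partition of $E(H)$ into boundedly many \emph{classes}, each of size $\Omega(n^2)$.
\end{itemize}

The \emph{vector} of a set of edges lists how many it has in each class. A vector is \emph{balanced} if it is a real combination of vectors of allowed triangles. It is \emph{divisible} if, in addition, its entries are even integers with sum divisible by $3$.

The \emph{flip graph} has $E(H)$ as its nodes, two being adjacent if they are opposite edges of a member of $\K$. A \emph{handle} is an octahedron with allowed faces and a distinguished pair of opposite faces. Its \emph{type} is the vector of the hexagon formed by the other six edges.

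A \emph{disk} for a closed walk $W$ is a triangulated polygon whose boundary is labeled by $W$, whose interior vertices are new vertices, whose interior edges are new edges, and whose triangles are allowed.

A \emph{weighting} assigns weights in $[0,n^{-0.9}]$ to allowed triangles so that the \emph{load} of each edge, the total weight of the triangles containing it, is at most $1$. We write $\phi(T)$ for weights and $\phi(e)$ for loads.

We call $H$ a \emph{host} if it has no isolated vertices and satisfies the following principles.
\begin{enumerate}
\item[(H1)] Every member of $\K$ lies in a zone, every edge lies in an allowed triangle, and every allowed triangle lies in many members of $\K$.
\item[(H2)] Any two vertices of a zone, possibly equal, are joined in that zone by many walks of length $3$. Every closed walk of length at most $9$ in a zone has many disks, and so does every figure-eight formed from two allowed triangles.
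\item[(H3)] Any two edges in the same class are joined by many walks in the flip graph, of some bounded length at least $2$.
\item[(H4)] There is a set $\Lambda$ of types, each the type of many handles, such that every divisible vector is an integer combination of $\Lambda$.
\item[(H5)] There is $\eps>0$ such that, whenever $F\subseteq H$ has maximum degree at most $\eps n$ and its vector is within $o(n^2)$ of a balanced vector, $H-F$ has a weighting with all loads $1-o(1)$.
\end{enumerate}
By (H1), each edge lies in many allowed triangles, and so does each vertex. By (H4), the types in $\Lambda$ span the balanced vectors over the reals.

A \emph{partial embedding} is a face system on a subgraph of $G$ in which some faces are marked as \emph{gaps} and the others are \emph{prescribed}, subject to three conditions. Each gap is a walk of $H$ inside a zone. Each link at a vertex of $H$ contains a corner of a gap. Each vertex outside $H$ has at most one link.

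A \emph{completion} is a face system on a larger subgraph of $G$ that has one link at each of its vertices, contains all the prescribed faces, and otherwise consists of allowed triangles. Note that the union of two edge-disjoint partial embeddings, one of which lies in $H$, is a partial embedding.

\subsection{Covering most edges}

For a set $Q$ of oriented triangles, let $\phi(Q)=\sum_{T\in Q}\phi(T)$.

\begin{lemma}\label{lem-nibble}
Let $\phi$ be a weighting of a host, and let $\Q$ be a family of $n^{O(1)}$ sets of oriented triangles. There is a partial embedding, using only edges of positive load, such that
\begin{itemize}
\item its prescribed faces are allowed triangles;
\item each vertex $v$ has degree $d_\phi(v)+o(n)$, where $d_\phi(v)=\sum_{e\ni v}\phi(e)$, and has $o(n)$ gap corners;
\item each $Q\in\Q$ contains at least $\phi(Q)-o(n^2)$ prescribed faces.
\end{itemize}
\end{lemma}
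\begin{proof}
Assign each allowed triangle to one zone containing it, and write $\phi=\phi_1+\dots+\phi_J$ accordingly. Put $k=\lceil\log n\rceil$. Independently give each edge $e$ at most one color, choosing color $j$ with probability
$$p_j(e)=\frac{\phi_j(e)+1/k}{1+J/k}.$$
Give each arc $(v,u)$ an independent uniform label $h(v,u)\in\mathbb Z_k$. An oriented triangle $T$ assigned to zone $j$ is \emph{eligible} if its edges have color $j$ and $h(v,u')=h(v,u)+1$ at each of its corners $u\to v\to u'$. Select each eligible triangle independently with probability $\sqrt n\,k^3\phi(T)/\prod_{e\in T}p_j(e)$, which is less than $1$.

Condition on the color $j$ and the two labels of an edge $e$. The triangles through a given arc of $e$ are then selected independently. The expected number selected from any given set of them is $\sqrt n/p_j(e)$ times the $\phi_j$-weight of that set, which is at most $(1+o(1))\sqrt n$. By Chernoff's bound, the polynomially many such numbers that we need are all within $n^{1/3}$ of their expectations. Sum over arcs, and apply Hoeffding's inequality to the colors and labels. With high probability:
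\begin{itemize}
\item each arc lies in at most $\Delta=(1+o(1))\sqrt n$ selected triangles;
\item $\sqrt n(\phi(Q)+o(n^2))$ members of each $Q\in\Q$ are selected;
\item each vertex $v$ lies in $\sqrt n(d_\phi(v)+o(n))$ selected triangles and on $d_\phi(v)+o(n)$ colored edges;
\item each label occurs on $O(n/k)$ arcs into or out of each vertex.
\end{itemize}
Two arcs lie in at most one oriented triangle. So Theorem~\ref{thm-egj} gives arc-disjoint selected triangles, with at least $\phi(Q)-o(n^2)$ in each $Q$ and $d_\phi(v)+o(n)$ at each $v$. Sets too small for that theorem can be ignored, since these estimates are trivial for them.

Discard every triangle having an edge with label $0$ on one of its arcs. A discarded triangle at $v$ has an edge at $v$ carrying one of the labels $-1,0,1$, so each vertex loses $o(n)$ triangles. Prescribe the remaining triangles, and keep only the edges that lie on them. In each color, the uncovered arcs form a digraph with equal in- and out-degrees. Split it into closed walks and make these the gaps. They lie in zones and have $o(n)$ corners at each vertex. Labels increase along prescribed corners and never pass through $0$, so every link contains a gap corner.
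\end{proof}

\subsection{Filling gaps}

Gluing a disk into a face creates an extra link at each of its interior vertices. We avoid this by connecting those vertices to faces that already exist.

Take a disk for a walk $W$ as in (H2). By (H1), we can insert a new vertex into any of its triangles in many ways. After boundedly many insertions, each corner of $W$ lies on at least two triangles containing no other corner of $W$. Call such triangles \emph{private} to that corner.

Next, for each interior vertex $v$ in turn, take a current triangle $[v,p,q]$ and new vertices $p',q'$ with $vpqp',\,vpp'q'\in\K$. Apply both steps of Construction~\ref{con-merge} to $[v,p,q]$ and $[v,p',q']$, and call $[v,p',q']$ a \emph{port}. Each corner still has two private triangles. We call the result a \emph{ported disk}. Its new vertices are partitioned into ports, and by (H1) and (H2) every such $W$ has many ported disks.

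Suppose that $W$ and the ports are faces of a face system, and that the other new edges are absent from it. Then we can replace $W$ and the ports by the triangles of the ported disk. This does not change the number of links at any vertex.

Call $X\subseteq H$ \emph{$c$-rich} if, for all roots as in (H2), there are many walks of length $3$ and many ported disks with all new edges in $X$, with constant $c$.

\begin{lemma}\label{lem-complete}
For a given host and all $c,\sigma>0$, there is $\mu>0$ with the following property. Suppose that a partial embedding has at most $\mu n$ gap corners at each vertex and is edge-disjoint from a $c$-rich graph $X$. Then it has a completion whose added edges form a subgraph of $X$ with maximum degree at most $\sigma n$.
\end{lemma}
\begin{proof}
Choose $\alpha$ small in terms of $c$ and $\sigma$, and then $\mu$ small in terms of $\alpha$. Implicit constants in this proof do not depend on $\alpha$ or $\mu$.

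\emph{A supply of ports.} For each $W$ as in (H2), regard its ported disks in $X$, of one fixed shape, as at least $cn^{3j}$ sequences of $j$ ordered triples. Call a sequence of $i$ triples \emph{good} if it extends to at least $2^{-i}cn^{3(j-i)}$ of them. If $i<j$, a good sequence has at least $2^{-i-1}cn^3$ good extensions by one triple. Let $\Q$ consist of all these sets of extensions, viewed as sets of oriented triangles.

Apply Lemma~\ref{lem-nibble} with weight $\alpha/n$ on each allowed triangle of $X$. Add the resulting partial embedding to ours, and call its prescribed faces the \emph{supply}. Its graph has maximum degree at most $2\alpha n$. Choosing ports one at a time shows that each $W$ has $\Omega((\alpha n^2)^j)$ ported disks in $X$ whose ports all belong to the supply.

The proof of Lemma~\ref{lem-greedy} now applies to these ported disks. There are at most $\alpha n^2$ supply faces, and at most $2\alpha n$ at each vertex. A new edge that is not a port edge joins a port either to a root or to another port. Hence forbidding a graph of maximum degree $3\alpha n$ for such edges excludes only $O(\alpha)(\alpha n^2)^j$ choices. For a parameter $\nu$ in place of the $\mu$ of that lemma, overused vertices and previously used ports exclude a further $O(\sqrt\nu+\nu/\alpha)(\alpha n^2)^j$ choices. Both losses are affordable for $\nu=O(\mu^{1/4})$.

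\emph{Shortening the gaps.} View each gap of length more than $9$ as a polygon, and triangulate it in a zigzag, so that each corner meets at most two diagonals. By Lemma~\ref{lem-greedy}, realize each diagonal as a walk of length $3$ in $X$, inside the zone of that gap. Now all gaps have length at most $9$, each vertex has $O(\mu^{1/2}n)$ gap corners, and every link at a vertex of $H$ still contains one.

\emph{Filling the gaps.} Fill every gap with a ported disk. Each vertex lies in $O(\mu^{1/4}n)$ of them. Every link at a vertex of $H$ now has two private triangles of its own.

\emph{Merging the links.} At each vertex of $H$, list the links in some order. For each consecutive pair, turn one private triangle from each into a figure-eight, using no triangle twice. By Construction~\ref{con-merge}, every vertex now has one link. Each vertex lies on $O(\mu^{1/4}n)$ figure-eights, so we can fill all of them with ported disks.

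The added edges have maximum degree $2\alpha n+O(\mu^{1/8}n)\le3\alpha n\le\sigma n$.
\end{proof}

\section{Handle addition for the remaining edges}

We now use flips and handles to insert the edges that Lemma~\ref{lem-complete} leaves unused. The set $S$ below holds a few edges that we will want to place by hand.

\begin{theorem}\label{thm-absorb}
Let $H\subseteq G$ be a host. Let $\PP$ be a partial embedding whose graph $P$ contains all edges of $G$ outside $H$, where $P\cap H$ has maximum degree $o(n)$. Let $S$ be a set of $O(1)$ edges of $H$ outside $P$. Then there is a set $L$ with $S\subseteq L\subseteq E(H)$ and maximum degree at most $n/100$ such that:
\begin{enumerate}
\item[(a)] $\PP$ has a completion with graph $G-L$;
\item[(b)] if $S'\subseteq S$ and the vector of $L\setminus S'$ is divisible, then $\PP$ has a completion with graph $G-S'$.
\end{enumerate}
\end{theorem}
\begin{proof}
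Take $\eps\le1/100$ as in (H5), small enough that deleting any graph of maximum degree $\eps n$ from $H$ leaves a $c$-rich graph, for a fixed $c>0$. Let $\mu$ be given by Lemma~\ref{lem-complete} for $c$ and $\sigma=\eps/2$. Choose $\rho>0$ small in terms of these constants. Put $M=\lceil\rho n^2\rceil$ and $\mathbf s=\sum_{\lambda\in\Lambda}\lambda$. All entries of $\mathbf s$ are positive, because $\Lambda$ spans the vectors of allowed triangles.

\emph{Reserving edges.} Form $X_0$ by keeping each edge of $H$ outside $P\cup S$ independently with probability $\rho$. A count of configurations with $j$ new vertices changes by $O(n^{j-1})$ when one of the $O(n)$ edges at a root is changed, and by $O(n^{j-2})$ for any other edge. So by McDiarmid's inequality, we may assume that $X_0$ is $c'$-rich for some $c'=c'(\rho)>0$, has maximum degree at most $2\rho n$, and has at most $2M/3$ edges.

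By Lemma~\ref{lem-greedy}, choose disjoint sets $X\supseteq X_0\cup S$, $D$ and $Y$ of edges of $H$ outside $P$, with vectors $M\mathbf s$, $3M\mathbf s$ and $4M\mathbf s$, and maximum degree $O(\sqrt\rho\,n)$. Call their edges \emph{reserved}. Split $D$ into \emph{packets} of six edges, with $3M$ packets of each vector $\lambda\in\Lambda$.

For the $i$th class, apply Theorem~\ref{thm-mont} with $h=2Ms_i$. Identify the sets $Y$ and $Y'$ of that theorem with the edges of this class in $Y$ and in $X\cup D$, respectively, and call the elements of $U$ \emph{slots} of this class. The slots have total vector $6M\mathbf s$, so we can split them into groups of six, each with vector in $\Lambda$.

Let $\mathcal R$ consist of the packets, together with all sets of six distinct edges obtained by choosing one neighbor for each slot of a group. Every reserved edge lies in $O(1)$ members of $\mathcal R$. Moreover:
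\begin{quote}
$(*)$ If $X'\subseteq X\cup D$ has vector $2M\mathbf s$, then $X'\cup Y$ can be partitioned into members of $\mathcal R$.
\end{quote}

\emph{Switches.} A \emph{switch} for $R\in\mathcal R$ consists of a handle on new vertices whose type is the vector of $R$, together with six walks in the flip graph. For each $e\in R$ there is a walk $e=f_0,f_1,\dots,f_\ell$, with $f_1,\dots,f_{\ell-1}$ on new vertices, and these walks end at the six different edges of the hexagon. By (H3) and (H4), each $R$ has many switches.

We make a switch into a partial embedding that does not use $R$. Prescribe the two distinguished faces of the handle, oriented as in Construction~\ref{con-handle}, and make their reverses gaps. For each step $f_{i-1}f_i$, prescribe the two triangles of the corresponding $K_4$ that contain $f_i$, coherently oriented, and make the reverse of the quadrilateral around them a gap. All these gaps lie in zones by (H1).

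In any completion that does not use $R$, we can \emph{activate} the switch. Along each walk, flip $f_1$ to $f_0$, then $f_2$ to $f_1$, and so on. This frees the hexagon, which we put back by Construction~\ref{con-handle}. The net effect is to add exactly the edges of $R$, and all faces created are allowed triangles.

By Lemma~\ref{lem-greedy}, choose switches for all $R\in\mathcal R$, edge-disjoint from each other, from $P$ and from the reserved edges. In the same way, choose for each $v\in V(H)$ an allowed triangle $T_v$ through $v$, so that each vertex lies in $o(n)$ of them. Prescribe one orientation of $T_v$ and make the other a gap. The edges of $H$ mentioned so far have maximum degree $O(\rho^{1/4}n)\le\min\{\mu,\eps/2\}n$.

\emph{Two completions.} Apply Lemma~\ref{lem-complete} to the union of $\PP$, the switches and the triangles $T_v$, taking as the rich graph all edges of $H$ not yet mentioned. This gives a completion with graph $P_1$, say.

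Let $F$ consist of $P_1\cap H$ and the reserved edges. It has maximum degree at most $\eps n$. Every edge of $P_1$ outside $P$ lies on two faces that are allowed triangles, and $8M\mathbf s$ is balanced. So the vector of $F$ is within $o(n^2)$ of a balanced vector. By (H5) and Lemma~\ref{lem-nibble}, there is a partial embedding using all but $o(n)$ edges of $H-F$ at each vertex. Add each remaining edge $uv$ of $H-F$ with the gap $[u,v]$.

Unite this with the first completion, in which we now mark the faces $T_v$ as gaps and prescribe all other faces. The result is a partial embedding of all non-reserved edges of $G$, with $o(n)$ gap corners at each vertex. Complete it by Lemma~\ref{lem-complete}, using a subgraph $X_1\subseteq X_0$ of maximum degree at most $\sigma' n$, where $\sigma'$ is small in terms of $\rho$. The switches are intact, and (a) holds with $L=(X\setminus X_1)\cup D\cup Y$.

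\emph{Absorption.} Let $S'$ be as in (b). The vector of $X_1\cup S'$ is $8M\mathbf s$ minus that of $L\setminus S'$, so it is divisible. Its entries are $O(\sigma'n^2)$. By (H4), it equals $\sum_\lambda u_\lambda\lambda$ for integers $u_\lambda=O(\sigma'n^2)$, so $|u_\lambda|\le M$.

Let $X'$ consist of $X\setminus(X_1\cup S')$ and $M+u_\lambda$ packets of each vector $\lambda$. Its vector is $2M\mathbf s$. By $(*)$, the set $X'\cup Y$ is partitioned by members of $\mathcal R$. Together with the remaining packets, they partition $L\setminus S'$. Activate their switches.
\end{proof}

Flips and handles also give a convenient test for (H5). Moving fractional weight between opposite edges of a $K_4$ is an idea of Dross~\cite{Dro16}.

\begin{proposition}\label{prop-weights}
Suppose that $H$ satisfies (H1), (H3) and (H4), and that each edge lies in $(1/2+o(1))n$ allowed triangles. Then $H$ satisfies (H5).
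\end{proposition}
\begin{proof}
Weight $2/n$ on all allowed triangles gives loads $1+o(1)$, so the vector of $H$ is within $o(n^2)$ of a balanced vector. The same is then true of $H-F$. Give each allowed triangle of $H-F$ weight $2/n$, and write the loads as $1+\xi(e)$, where $\xi(e)=O(\eps)$. After changing each $\xi(e)$ by $o(1)$, the vector of class sums of $\xi$ is balanced. It therefore equals $\sum_\lambda u_\lambda\lambda$ with real $u_\lambda=O(\eps n^2)$. We cancel $\xi$ by changing each weight by $O(\eps/n)$. For small $\eps$, the handles and walks of (H3) and (H4) still exist in many ways in $H-F$.

In a handle, put weight $-1/2$ on the distinguished faces and $1/2$ on the other six. This gives load $1$ on the hexagon and $0$ elsewhere. Average over all handles of type $\lambda$ in $H-F$, and subtract $u_\lambda$ times the result. Weights change by $O(\eps/n)$ and loads by $O(\eps)$. After doing this for all $\lambda$, the new error $\xi$ sums to zero on each class.

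On a class $E$ of $H-F$ we now have $\xi=\sum_{e,f\in E}\xi(e)(\mathbf 1_e-\mathbf 1_f)/|E|$. If $e$ and $f$ are opposite in a member of $\K$, then $\mathbf 1_e-\mathbf 1_f$ is the load of weight $1/2$ on its two triangles containing $e$ and $-1/2$ on the other two. For general $e$ and $f$, add these along a walk from (H3) and average over such walks. A walk of length $\ell$ receives a coefficient $O(\eps n^{-2\ell})$, and a given triangle is involved in $O(n^{2\ell-1})$ walks of that length. So subtracting $\xi$ changes each weight by $O(\eps/n)$.

For small $\eps$ the weights stay positive, and all loads are $1+o(1)$. Scale them by $1-o(1)$.
\end{proof}

\section{The three cases}

Call a set \emph{sparse} if it has at least $(1/4-o(1))n$ vertices and spans $o(n^2)$ edges. By the degree condition, a sparse set has $(1/4+o(1))n$ vertices, and all but $o(n^2)$ pairs between it and its complement are edges.

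Passing to a subsequence, we may assume that one of the following holds, where $(A,B)$ is a maximum cut.
\begin{description}
\item[Case 1.] $w^*(G)=\Omega(n^2)$.
\item[Case 2.] $w^*(G)=o(n^2)$, and both $G[A]$ and $G[B]$ have $o(n^3)$ triangles.
\item[Case 3.] $w^*(G)=o(n^2)$, and $G[A]$ has $\Omega(n^3)$ triangles.
\end{description}
In Cases 2 and 3, (\ref{eq-defect}) shows that each side has $(1/2+o(1))n$ vertices, and that almost every vertex has defect $o(n)$ and hence $(1/4+o(1))n$ neighbors on its own side. Consequently, if a side contains a sparse set, then the rest of that side is sparse too.

\subsection{Comparison with existing literature}

Exact results on the genus of very dense graphs have mostly come from current graphs and concern special families. Besides \cite{Rin74,JR80,Sun20}, these include $K_n-K_6$ in \cite{GR76}, families of graphs $K_n-K_k$ with unbounded $k$ in \cite{Kor98}, the octahedral graphs in \cite{JR78,Sun24a}, and $K_n-C_5$ in \cite{Sun26}. The closest exact result to ours is due to Sun~\cite{Sun24b}, who handled all graphs of minimum degree $n-2$ when $6\mid n$.

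Hypergraph matchings were used to estimate the genus of random graphs by Archdeacon and Grable~\cite{AG95} and by R\"odl and Thomas~\cite{RT95}. Jing and Mohar~\cite{JM24} used them to approximate the genus of arbitrary dense graphs. These methods leave $o(n^2)$ edges outside triangular faces.

Our way of removing that error follows the absorption strategy for graph decompositions \cite{BKLO16,DP24}, with Montgomery's template~\cite{Mon14}. The additional difficulty here is that every vertex must end up with a single link. The division into cases parallels the proof of Nash-Williams' conjecture by Delcourt and Postle~\cite{DP26}, who also remove atypical vertices and then work with triangles that cross the cut.

\subsection{The nontriangular face and the crosscaps}\label{sec-seed}

In each case we will define a host $H$ and a partial embedding $\PP$, which always begins as follows. Some zone contains $\Omega(n^4)$ members of $\K$. By a theorem of Erd\H os~\cite{Erd64}, it contains four disjoint sets of ten vertices, colored $1,2,3,4$, all of whose transversals are in $\K$. On these vertices choose a cycle $C$ of length $3+r$, with color sequence
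$$123,\quad 1213,\quad 12134,\quad 123123,\quad 1231213\quad\text{or}\quad 12312134.$$
Disjointly from $C$ and from each other, choose $\kappa$ sequences $x_1,\dots,x_7$ with colors $1234123$. The seven allowed triangles $x_ix_{i+1}x_{i+2}$, with indices modulo $7$, form a M\"obius band bounded by the edges $x_ix_{i+2}$. Prescribe $C$ and the boundaries of the bands as faces, and make their reverses gaps. Put the interior edges of the bands into $S$.

In Case 3 we will also prescribe a few quadrilaterals and put both diagonals of each into $S$. Let $S'$ consist of the interior edges of the bands and one diagonal of each quadrilateral. We \emph{finish} a completion by gluing in the bands and drawing these diagonals. Finishing the completion in Theorem~\ref{thm-absorb}(b) gives the embedding required by Theorem~\ref{thm-form}. So it is enough to make the vector of $L'=L\setminus S'$ divisible.

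Finishing the completion in Theorem~\ref{thm-absorb}(a) embeds the connected graph $G-L'$ in a surface whose Euler genus has the parity of $\kappa$. By (\ref{eq-euler}),
\begin{equation}\label{eq-six}
|L'|\equiv0\pmod 6 .
\end{equation}

Each cut used in Cases 2 and 3 has two of the four colors on each side. Inspecting the six color sequences gives $w(C)\le4$. Since $C$ crosses the cut an even number of times, $w(C)\equiv2r\equiv4m\equiv2w(G)\pmod6$. Also $w(G)\ge0$ by (\ref{eq-defect}). Hence
\begin{equation}\label{eq-t}
t=\frac{2w(G)-w(C)}6\quad\text{is a nonnegative integer, and}\quad t\ge\frac{w(G)-2}3 .
\end{equation}
If the finished embedding of $G-L'$ has $\tau$ inner triangular faces, then summing the weights of its faces gives
\begin{equation}\label{eq-tau}
w(L')=3(t-\tau).
\end{equation}
In those cases no allowed triangle is inner, so our task will be to prescribe exactly $t$ inner faces.

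\subsection{Case 1}

Let $H=G$, let $\K$ contain all copies of $K_4$, and use one zone and one class. By (\ref{eq-six}), the vector of $L'$ is divisible, so we only need to check that $H$ is a host. Any three vertices have at least $n/4$ common neighbors, which gives (H1) and the first part of (H2). There are $\Omega(n^3)$ triangles, so supersaturation gives many octahedra, and (H4) holds.

\emph{Principle (H2).} Let $W=[v_1,\dots,v_\ell]$ be a closed walk of bounded length. Choose new vertices $p_i$ adjacent to $v_i$ and $v_{i+1}$, and then $q_i$ adjacent to $v_i$, $p_{i-1}$ and $p_i$. This triangulates a collar of $W$ and leaves a cycle on distinct vertices to be filled.

For a cycle $x_1\dots x_k$ with $k\ge5$, a new common neighbor of $x_1,x_2,x_4$ splits it into a triangle, a $4$-cycle and a $(k-1)$-cycle. So it remains to fill a $4$-cycle $x_1x_2x_3x_4$. If its vertices have many common neighbors, use one of them. Otherwise their sets of non-neighbors $U_1,\dots,U_4$ partition the vertex set up to $o(n)$ vertices, and each has size $(1/4+o(1))n$. If there are many edges $u_1u_3$ between $U_1$ and $U_3$, use the triangles
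$$x_2x_3u_1,\quad x_3x_4u_1,\quad x_4x_1u_3,\quad x_1x_2u_3,\quad x_2u_1u_3,\quad x_4u_1u_3 .$$
The same works for $U_2$ and $U_4$. If neither pair has many edges, the degree condition forces almost all other pairs of vertices to be edges. Then the cut separating $U_1\cup U_3$ from the rest has weight $o(n^2)$, which is excluded in this case.

\emph{Principle (H3).} The flip graph has $N=\Theta(n^2)$ nodes and minimum degree $\Omega(N)$. We claim that every partition of its nodes into two sets of size $\Omega(N)$ has $\Omega(N^2)$ adjacent pairs across it.

The claim implies (H3). Indeed, the set of nodes reached from a given edge by many walks of length at most $i$ grows by $\Omega(N)$ with each increase of $i$, until its complement is smaller than half the minimum degree. At that point every node has $\Omega(N)$ neighbors in it.

To prove the claim, color the edges of $G$ red and blue, with $o(N^2)$ adjacent pairs of different colors. We show that one color has $o(n^2)$ edges. All but $o(n^2)$ edges are \emph{clean}, meaning that they share the color of all but $o(n^2)$ of their neighbors in the flip graph. Two clean edges with many common neighbors have the same color. Whenever we use a sparse set, we also disregard the edges inside it, and the edges at the $o(n)$ vertices that miss more than $o(n)$ vertices across the cut it defines. There are three possibilities.

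Suppose that there is no sparse set. For clean edges $xy$ and $xy'$, the common neighborhood of $x,y,y'$ spans many edges, so $xy$ and $xy'$ have the same color. The clean edges have a component containing almost all vertices, and it is monochromatic.

Suppose that there is a sparse set $I$, but none disjoint from it. Take clean edges $uv$ and $u'v'$ with $u,u'\in I$. The vertices $v,v'$ have at least $(1/4-o(1))n$ common neighbors outside $I$, and these span many edges. So $uv$ and $u'v'$ have the same color, say red. Each clean edge outside $I$ has many neighbors among the edges leaving $I$, so it is red too.

Finally, suppose that $I_1$ and $I_2$ are disjoint sparse sets, and let $J$ be the rest of the vertex set. The cut $(I_1\cup I_2,J)$ has weight $\Omega(n^2)$, so $e(J)\ge(1/16+\Omega(1))n^2$. Almost every $I_1I_2$-edge is adjacent in the flip graph to almost every edge inside $J$. So almost all edges of these two kinds have one color, say red. Consider a clean edge $uv$ with $v\in J$ and, say, $u\in I_1$. If $N(v)\cap J$ spans many edges, then $uv$ is red. Otherwise $N(v)\cap J$ is sparse, and the bound on $e(J)$ shows that the rest of $J$ spans many edges. Then, for almost every $v'\in N(v)\cap J$, the set $N(v')\cap J$ spans many edges. By the previous sentences, almost all edges between $I_2$ and $N(v)\cap J$ are red. Almost all of these are neighbors of $uv$, so $uv$ is red.

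\emph{Principle (H5).} Let $w^*(G)\ge\eta n^2$, and take $\eps$ small in terms of $\eta$. Put $k=\lceil\log n\rceil$. Let $U$ be a random $k$-set of vertices containing a given edge of $G-F$. By Theorem~\ref{thm-ggr} and standard concentration, with probability $1-o(1)$ the graph $(G-F)[U]$ has minimum degree at least $(3/4-2\eps)k$ and satisfies $w^*\ge\eta k^2/4$. In that event it has a fractional triangle decomposition, by Theorem~\ref{thm-dp}.

Add up one such decomposition for every $k$-set that has one, and divide by $\binom{n-2}{k-2}$. All loads lie between $1-o(1)$ and $1$, and all weights are at most $(k-2)/(n-2)$. This completes Case 1.

\subsection{Exceptional vertices}\label{sec-items}

In the other two cases, $H$ omits a set $Z$ of $o(n)$ vertices, and $V(H)$ is divided into \emph{parts}. We prescribe all faces at $Z$ as follows.

For each edge $zz'$ inside $Z$, pick two common neighbors $p,q$ in one part, and prescribe $[z,z',p]$ and $[z',z,q]$. No vertex is picked twice for the same member of $Z$. An \emph{item} at $z$ is either a directed path $q,z',p$ obtained in this way, or a single neighbor of $z$ in $V(H)$ that lies on no such path. Each item belongs to the part containing its ends.

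We will order the items at $z$ cyclically so that the last vertex $u$ of each item is joined to the first vertex $u'$ of the next by an edge of $H$ that has not been used before and is not in $S$. Prescribing the faces $[z,u,u']$ then gives $z$ a single link containing all its neighbors. Altogether this uses $O(|Z|)=o(n)$ edges of $H$ at each vertex.

No edge of $H$ will lie on two prescribed faces, and every link at a vertex of $H$ will involve an edge of $H$. So every such link contains a gap corner, however the remaining arcs are arranged into gaps.

\subsection{Case 2}

On each side, the neighbors on that side of a typical vertex form a sparse set, so the rest of the side is sparse too. Hence there are $\theta\to0$, with $\theta\ge n^{-1/10}$, and a partition $V_1^0,\dots,V_4^0$ into sets of size $n/4\pm\theta^2n$, such that $G$ differs from the corresponding complete $4$-partite graph in at most $\theta^4n^2$ pairs.

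Let the part $V_i$ consist of the vertices whose neighborhood differs from $V(G)\setminus V_i^0$ in at most $\theta n$ places. Let $Z$ contain the remaining vertices. Then $Z$ and each $V_i\,\triangle\,V_i^0$ have size at most $\theta^2n$.

\emph{The host.} Let $H$ consist of the edges between different parts, let $\K$ contain all copies of $K_4$ in $H$, and use one zone. For $j=2,3,4$, \emph{cut $j$} separates $V_1\cup V_j$ from the other two parts. Each $z\in Z$ is placed on the side where it has fewer neighbors in $V(H)$. Write $w_j$ and $t_j$ for the corresponding values of $w$ and $t$. Class $j$ consists of the edges of $H$ that are inner for cut $j$.

Every vertex of $H$ misses only $o(n)$ vertices in the other parts, which gives (H1). It also gives (H3), with walks of length $2$ or $3$. Every allowed triangle has vector $(1,1,1)$ and every handle has type $(2,2,2)$, which gives (H4). The proof of (H2) from Case 1 applies, because a $4$-cycle without many common neighbors meets all four parts, and then there are many edges between $U_1$ and $U_3$. Proposition~\ref{prop-weights} gives (H5).

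If $L'$ has $l_j$ edges in class $j$, then $w_j(L')=3l_j-|L'|$. By (\ref{eq-six}) and (\ref{eq-tau}), it is enough to prescribe exactly $t_j$ inner faces for each cut $j$.

\emph{Two cuts have room to spare.} Suppose that some $z\in Z$ has defect at most $\theta n/10$ for two cuts. The two sides opposite to $z$ cover all parts but one, say $V_i$. So $z$ misses at most $\theta n/5$ vertices of the other parts, and by its degree it has at most $(3\theta/10+O(\theta^2))n$ neighbors in $V_i$. This would put $z$ in $V_i$, a contradiction.

Hence for at least two cuts, which we name $3$ and $4$, at least half the vertices of $Z$ have defect more than $\theta n/10$. By (\ref{eq-defect}) and (\ref{eq-t}), if $Z\ne\emptyset$ then $t_3,t_4=\Omega(\theta n|Z|)$, which is much larger than $|Z|^2$.

For an edge $zz'$ inside $Z$, pick $p,q$ so that its two faces are not inner for cut $2$. This is possible: if $z$ and $z'$ are on the same side, each has at least $(3/8-o(1))n$ neighbors on the other side, so they have many common neighbors there.

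\emph{Ordering the items.} Fix $z\in Z$. Let $d_i$ be the number of its items in $V_i$, and let $d=\sum_i d_i$. Then $d\ge(3/4-o(1))n$ and $d_i\le(1/4+o(1))n$. We order the items along an Euler tour of a loopless multigraph on $\{1,2,3,4\}$ with degrees $2d_i$.

Any such tour can be realized. Place the items in accordance with it, minimizing the number of junctions that are not available edges of $H$. Any two of the $d_i$ sum to at least $(1/4-o(1))n$. So at a bad junction, one of the two items belongs to a part with $\Omega(n)$ items. Exchanging it with another item of that part makes all four affected junctions good, for all but $o(n)$ choices. Thus there are no bad junctions.

For cut $j$, let $\delta_j$ be the number of items on the side opposite to $z$ minus the number on the side of $z$. Then $\delta_j\ge-|Z|$ and $\delta_j\equiv d\pmod2$. Give multiplicity $\xi_j$ to the pair of parts on the side of $z$, and multiplicity $\xi_j+\delta_j$ to the opposite pair. The degrees are $2d_i$ precisely when
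\begin{equation}\label{eq-tour}
\sum_j(2\xi_j+\delta_j)=d,
\end{equation}
and then exactly $\xi_j$ of the faces $[z,u,u']$ are inner for cut $j$.

Put $\xi_j^0=\max\{0,-\delta_j\}$, except that $\xi_j^0=1$ if $j\in\{3,4\}$ and $\delta_j=0$. If $\xi_j\ge\xi^0_j$ for all $j$, then the multiplicities are nonnegative. The multigraph also has edges in both classes $3$ and $4$, so it is connected apart from isolated vertices. Moreover,
$$d-\sum_j|\delta_j|=d-\max_i|4d_i-d|=\min_i\min\{4d_i,\ 2d-4d_i\}\ge0 .$$
If some $\delta_j=0$, then every $d_i\ge(1/8-o(1))n$, and this quantity is $\Omega(n)$. Therefore $u_z=\frac12\big(d-\sum_j(2\xi_j^0+\delta_j)\big)$ is a nonnegative integer. The solutions of (\ref{eq-tour}) with $\xi_j\ge\xi_j^0$ arise by distributing $u_z$ \emph{units} among the three cuts. Each unit adds one inner face for the cut that receives it, and none for the other two.

\emph{Edges inside parts.} These form a graph of maximum degree $o(n)$. By Lemma~\ref{lem-greedy}, we can prescribe faces $[u,u',p]$ and $[u',u,q]$ on each such edge $uu'$, with $p$ and $q$ in whichever other parts we like. Each of these faces is inner for exactly one cut, of our choice. So each such edge supplies two more units.

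\emph{Distributing the units.} Let $\tau_j^0$ be the sum of the numbers $\xi_j^0$ over $Z$, plus the number of faces on edges inside $Z$ that are inner for cut $j$. For $j=3,4$ we have $\tau_j^0=O(|Z|^2)$, so $\tau_j^0\le t_j$. A vertex $z$ contributes to $\tau_2^0$ only if $\delta_2<0$, and it then contributes at most $|Z|$. Such a vertex has about equally many neighbors on the two sides, so its defect for cut $2$ is at least $(1/8-o(1))n$. By (\ref{eq-defect}) and (\ref{eq-t}), $\tau_2^0\le t_2$ as well.

Every distribution of the units gives a partial embedding to which Theorem~\ref{thm-absorb} applies: the uncovered arcs lie in $H$ and can be split into gaps arbitrarily. Take any one distribution. Since $\sum_jw_j(L')=0$, equation (\ref{eq-tau}) shows that the total number of units is $\sum_j(t_j-\tau_j^0)$. So we may instead give exactly $t_j-\tau_j^0$ units to cut $j$. This completes Case 2.

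\subsection{Case 3}

We use the maximum cut $(A,B)$. Choose $\theta\to0$, with $\theta\ge n^{-1/10}$, so that $w(G)\le\theta^3n^2$. Let $Z$ be the set of vertices with defect at least $\theta n$. By (\ref{eq-defect}) and (\ref{eq-t}),
\begin{equation}\label{eq-room}
|Z|\le\theta^2n\qquad\text{and}\qquad t\ge(\theta n|Z|-2)/3 .
\end{equation}
Let $H=G-Z$, with sides $A'$ and $B'$. Every vertex of $H$ has $(1/4+o(1))n$ neighbors on its own side and misses $o(n)$ vertices on the other.

\emph{The parts.} If any two vertices of a side are joined within it by many walks of length $2$ or $3$, make that side one part. Otherwise, along a subsequence, it has two vertices whose neighborhoods in the side are almost disjoint and have $o(n^2)$ edges between them. These neighborhoods cover almost the whole side, and almost all pairs inside each of them are edges. In that event, split the side into two parts, putting each vertex with the neighborhood in which it has more neighbors.

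We obtain parts $A_i$ and $B_j$ with the following properties. Every vertex has many neighbors in its part. Any two vertices of a part are joined inside it by many walks of length $2$ or $3$. Only $o(n^2)$ inner edges join different parts. Each $A_i$ spans many triangles.

\emph{The host.} The zones are the sets $A'\cup B_j$ and $A_i\cup B'$. Let $\K$ consist of the copies of $K_4$ that lie in a zone and have two vertices on each side. The inner edges form one class, and the edges between each $A_i$ and $B_j$ form a \emph{crossing class}. A triangle $aa'b$ with $a,a'\in A'$ extends to a member of $\K$ by almost any neighbor of $b$ in its part, and symmetrically. So the allowed triangles are those meeting both sides, (H1) holds, and each edge lies in $(1/2+o(1))n$ allowed triangles.

\emph{Principle (H2).} Walks of length $3$ are immediate. By symmetry, let $W$ be a closed walk of bounded length in $A'\cup B_j$. On each edge of $W$ erect a triangle with a new apex, chosen in $B_j$ if the edge meets $A'$ and in $A'$ otherwise. At each corner $v$, join the two apexes by a path of new neighbors of $v$. If $v\in A'$, use a path in $B_j$. If $v\in B_j$, use a path of length $2$ or $3$ alternating between $A'$ and $N(v)\cap B_j$.

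This triangulates a collar of $W$. It leaves a cycle in the zone with no two consecutive vertices in $A'$. Cut off each of its vertices in $A'$ by a fan over a new path in $B_j$. Fill the remaining cycle, which lies in $B_j$, with a new vertex of $A'$. Each step has many choices.

Now take a figure-eight at $v\in A_i$, say. If one of its triangles is $vab$ with $a\in A'$, choose a new $b'$ with $vabb'\in\K$. The triangles $vab'$ and $abb'$ replace the path $v,a,b$ by $v,b',b$. After at most two such steps, the walk lies in $A_i\cup B'$, and the previous argument applies.

\emph{Principle (H3).} In the flip graph, each edge inside $A'$ is adjacent to almost all edges inside $B_1$, and each edge inside $B'$ to almost all edges inside $A_1$. This connects the inner class by many walks of length $2$ or $3$.

Let $ab$ and $a'b'$ be edges between $A_i$ and $B_j$. For each triangle $uu'u''$ in $A_i$, walk from $a$ to $u$ and from $u'$ to $a'$, and pass from $u$ to $u'$ either directly or through $u''$. By pigeonhole, $a$ and $a'$ are joined in $A_i$ by many walks of each of two consecutive lengths $\ell$ and $\ell+1$. Taking $\ell-2$ arbitrary steps from $b$ and then walking to $b'$ gives many walks in $B_j$ of one of these two lengths. For almost every pair of such walks $(a_s)$ and $(b_s)$ of equal length, the edges $a_sb_s$ form a walk in the flip graph.

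\emph{Principles (H4) and (H5).} Take an octahedron formed by a $4$-cycle in $B_j$ and two vertices in $A_i$ and $A_{i'}$, where possibly $i=i'$. Its type has two inner edges, two edges from class $A_iB_j$ and two from class $A_{i'}B_j$. There are many handles of each such type, and likewise with the sides exchanged. Differences of these types move two edges between crossing classes that share a part. So the types generate all vectors with even entries whose crossing total is twice their inner entry.

It follows that the balanced vectors are exactly those with $w=0$, and that (H4) holds. Proposition~\ref{prop-weights} gives (H5).

\emph{The faces at $Z$.} Neither side of the following alternative leaves us short of edges. A set of $(1/4-o(1))n$ vertices of $A$ spans many edges, since otherwise $A$ would be the union of two sparse sets. A set of $(1/4+\Omega(1))n$ vertices spans many edges by the degree condition. Two vertices $z,z'$ have at least $n/2$ common neighbors, so their common neighborhood spans many edges inside parts. We may therefore pick $p,q$ in Section~\ref{sec-items} so that $pq$ is an unused edge inside a part. Set these edges aside.

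Fix $z\in Z$. Suppose that it has $k$ items on one side and $k'\ge k$ on the other. Then $k\ge(1/4-o(1))n$ and $k'\ge(3/8-o(1))n$. Among the $k'$ items, treat separately those containing a vertex of $Z$, and the $o(n)$ vertices with more than $o(n)$ neighbors in the other part of their side. On the rest, the unused edges inside parts have minimum degree at least $k'-(1/4+o(1))n$.

A graph with $N$ vertices and minimum degree $\delta$ can be covered by $\max\{1,N-2\delta\}$ disjoint paths: add that many universal vertices and apply Dirac's theorem. So the $k'$ items can be joined into at most $(1/8+o(1))n$ paths, each within a part. Break these into exactly $k$ paths. Regarding the $k$ items on the first side as paths too, we have $k$ paths on each side.

Order the paths of $A'$ cyclically, with those in $A_1$ consecutive. Insert one path of $B'$ between each two consecutive paths of $A'$. Each position is incompatible with only $o(n)$ paths, and each path with only $o(n)$ positions, so this is possible by Hall's theorem. If there are two positions where the part of $A'$ changes, fill these first, using paths whose first vertices $b,b'$ lie in the same $B_j$.

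Since the cut is maximum, $z$ has at most $O(|Z|)$ more items on its own side than on the other. So it lies on $O(|Z|)$ inner faces.

To specify the gaps, replace each item $q,z',p$ in the link of $z$ by the arc from $q$ to $p$, and reverse the resulting cycle to get $C_z$. The cycles $C_z$ cover each uncovered arc once, and each edge $pq$ that was set aside once in each direction. If $C_z$ meets only one part of $A'$, it lies in a zone, and we make it a gap.

Otherwise $b$ and $b'$ divide $C_z$ into a path in $A_1\cup B'$ and a path in $A_2\cup B'$. Choose $a_i\in A_i$ joined to $b$ and $b'$ by unused edges, for $i=1,2$. Close the $i$th path through $a_i$, and use the four opposite arcs to form the cycle $ba_1b'a_2$ in $A'\cup B_j$, suitably oriented. These three closed walks are gaps.

Let $t'$ be $t$ minus the number of inner faces prescribed so far, which is $O(|Z|^2)$. By (\ref{eq-room}), either $Z=\emptyset$ and $t'=t\ge0$, or $t'\to\infty$.

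\emph{Parities.} We need exactly $t'$ further inner faces, and we also need $L'$ to meet each crossing class evenly. For the latter we prescribe a few edge-disjoint quadrilaterals, with their reverses as gaps and their diagonals in $S$. Passing to a subsequence, there are two possibilities.

Suppose that $t'\ge4$. For each of the at most four crossing classes $A_iB_j$, prescribe two quadrilaterals $[b,u,u',u'']$, where $b\in B_j$ and $uu'u''$ is a triangle in $A_i$. The diagonal $bu'$ belongs to this class and creates no inner face. The diagonal $uu''$ is inner and creates one. Initially choose the inner diagonal in exactly one quadrilateral for each class.

Given an even number of crossing classes, change the inner diagonal to the crossing one for half of them, and make the opposite change for the other half. This changes the parity of $L'$ in exactly those crossing classes and preserves the number of inner faces.

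Suppose instead that $t'\le3$. Then $Z=\emptyset$ and $w(G)\le11$ by (\ref{eq-t}). By (\ref{eq-defect}), a side has $n/2-x$ vertices with $|x|<2$, and it has minimum degree at least $n/4-x$. If it has two parts, each vertex of the smaller one has at least
$$(n/4-x)-(n/4-x/2-1)=1-x/2>0$$
neighbors in the other. So $\Omega(n)$ edges join the two parts.

If $A$ has two parts, then for each $j$ prescribe a quadrilateral $[a_1,a_2,b,b']$ on a $K_4$ with $a_i\in A_i$ and $b,b'\in B_j$. Its diagonals lie in the classes $A_1B_j$ and $A_2B_j$, and neither creates an inner face. Do the same with the sides exchanged. By changing diagonals, we can again change the parity of $L'$ in any even number of crossing classes, without changing the number of inner faces.

In either event, use Lemma~\ref{lem-greedy} to prescribe enough further edge-disjoint triangles in $A_1$, with their reverses as gaps, to bring the total number of inner faces to $t=o(n^2)$. Now apply Theorem~\ref{thm-absorb}.

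By (\ref{eq-tau}) and (\ref{eq-six}), $w(L')=0$ and $6$ divides $|L'|$. So $L'$ has an even number $|L'|/3$ of inner edges and an even number of crossing edges. The number of crossing classes that it meets oddly is therefore even. Change diagonals to correct these classes. Equations (\ref{eq-six}) and (\ref{eq-tau}) apply to the new $L'$ as well, so its vector is divisible.

This completes Case 3. In every case $G$ has the required embedding, contrary to the choice of our sequence. Theorems~\ref{thm-form} and~\ref{thm-main} follow.\qed

\section{Conclusion}

For large graphs, $3n/4$ is the exact minimum degree that forces the genus to equal its Euler lower bound, in both the orientable and the nonorientable setting. Some lower bound on $n$ is necessary: $K_7$ does not embed in the Klein bottle~\cite{Fra34}, and $K_{3,3,3,3}$ has no orientable triangular embedding~\cite{Jun75}. Our argument says nothing about small orders, where explicit constructions such as those of \cite{Sun20} are still needed. It would be interesting to know whether the full list of exceptions is short.

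The embeddings found here have no prescribed symmetry. In particular, we have shown that the triangular embeddings of $K_{12s+3+k}-K_k$ anticipated in \cite{Sun20} exist, but not that they can be generated by index 3 current graphs.

\end{document}
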